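\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\mbox{\rule{1ex}{1.4ex}}\vspace{1em}}
\newcommand{\res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sv}{\mathbf{S}}

\title{{\bf Mode estimates, convergence and modular invariance
without $C_2$-cofiniteness}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
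\maketitle

\begin{abstract}
Let $V$ be a strongly finitely generated vertex operator algebra of CFT
type. With no further assumption on $V$, we prove that $q$-traces of
products of geometrically-modified intertwining operators converge on
their whole natural domain when the inserted modules are tame. Tameness is
$C_1$-cofiniteness together with an integrality condition on $L(-1)$. It
holds for $V$ itself, for $C_2$-cofinite modules, and for all
$C_1$-cofinite modules of affine, Virasoro, principal $\mathcal{W}$- and
quasi-lisse algebras. If $V$ is rational, we prove that the one-point
traces with a tame insertion span a modular invariant space. In
particular, Zhu's theorem and the rationality of the central charge and
conformal weights hold for such $V$ without $C_2$-cofiniteness. If the
irreducible modules are also tame, we obtain Huang's modular invariance
theorem for any number of insertions. Estimates for modes and a
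differential inequality at the cusp replace the differential equations of
earlier proofs.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

In \cite{H3}, Huang constructed the chiral genus-one correlation functions
of a vertex operator algebra $V$ from $q$-traces of products of
intertwining operators and proved their modular invariance. He assumed that
(i) $V$ is of CFT type, that is, $V_{(n)}=0$ for $n<0$ and
$V_{(0)}=\C\mathbf{1}$; (ii) $V$ is rational, that is, its
$\mathbb{N}$-gradable weak modules are completely reducible; and (iii) $V$
is $C_2$-cofinite. In this paper we replace (iii) by conditions which put
no bound on the dimension of $V/C_2(V)$, and which hold even for the
universal Virasoro and affine algebras.

Huang's theorem extends those of Zhu \cite{Z} and Miyamoto \cite{M1}.
Condition (ii) has since been removed, at the price of pseudo-traces, by
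Miyamoto \cite{M2} for vertex operators and by Fiordalisi \cite{F} and
Huang \cite{H4} for intertwining operators; see also \cite{GZ} and
\cite{WY}. These works retain (iii). For vertex operators,
Arakawa--Kawasetsu \cite{AK}, Arakawa--van Ekeren--Li \cite{AEL} and
Shan--Yan--Zhu \cite{SYZ} have studied the larger class of quasi-lisse
algebras, and Hou--Li--Zhu \cite{HLZ} have studied affine algebras. Zhu
conjectured that (ii) implies (iii). As far as we know this is open; see
\cite{SY} for two special cases.

The general theorems just mentioned all start from a finite-dimensional
quotient, such as $V/C_2(V)$ or its quotient by Poisson brackets. Such a
quotient yields a differential equation in $\tau$, which is the source both
of convergence and of the $q$-expansions of the modular transforms. In our
setting no such equation is available at the outset, and both points need
new arguments.

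We now describe the results. Call a module $W$ {\it tame} if it is
$C_1$-cofinite and the operator $L(-1)$ on $W/C_2(W)$ is integral over the
Poisson center of $V/C_2(V)$. The module $V$ is always tame, and
Proposition \ref{examples} gives many other examples. Let $V$ be strongly
finitely generated and of CFT type. We prove the following.
\begin{enumerate}
\item The $q$-traces of products of geometrically-modified intertwining
operators with tame insertions converge absolutely when
$|q_{z_1}|>\cdots>|q_{z_n}|>|q_\tau q_{z_1}|$ (Theorem \ref{conv}). The
modules over which the trace is taken are arbitrary, and logarithms are
allowed.
\item If Zhu's algebra is finite-dimensional, the one-point traces with a
tame insertion lie in a finite-dimensional modular invariant space (Theorem
\ref{finite}). If $V$ is rational, they span such a space (Theorem
\ref{one-point}). So Zhu's theorem holds for $V$, and the central charge and
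conformal weights are rational numbers (Corollary \ref{weights}).
\item If $V$ is rational and its irreducible modules are tame, the
$n$-point traces extend analytically and span modular invariant spaces
(Theorem \ref{main}).
\end{enumerate}
Conditions (i)--(iii) imply that $V$ is strongly finitely generated
\cite{GN} and that its irreducible modules are $C_2$-cofinite \cite{ABD},
hence tame. Thus the third result contains the modular invariance theorem of
\cite{H3}.

One would like to prove that (i) and (ii) alone suffice. We do not reach
this statement: strong finite generation remains, and so does tameness for
insertions other than $V$. We also do not prove Zhu's conjecture. The first
result applies to many algebras which are neither $C_2$-cofinite nor
quasi-lisse, but we know no rational algebra of CFT type which fails (iii).
The last two results show that modular invariance for strongly finitely
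generated rational algebras does not depend on that conjecture.

The method has two parts. We first put norms on a module by assigning costs
to spanning monomials. In these norms the modes of $V$ grow polynomially
with the level, and those of an intertwining operator grow subexponentially.
The monomials are familiar from \cite{KL}, \cite{GN} and \cite{L2}, and a
level-dependent factor in the costs is modelled on Nagumo's device for the
Cauchy--Kovalevskaya theorem. We then turn the relations of Zhu's algebra
into a differential inequality with a doubly exponentially small error. A
Phragm\'en--Lindel\"of argument shows that a nonzero modular transform has a
leading term at the cusp. From that point on we follow Zhu's procedure of
subtracting traces, and Huang's reduction to one insertion by associativity.

Sections 1 and 2 contain the estimates for vertex operators and for
intertwining operators. Convergence and analytic extension are proved in
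Section 3. Section 4 introduces a modular invariant growth condition on
one-point functions, and Section 5 studies these functions at the cusp.
Modular invariance is proved in Section 6.

\paragraph{Notations and conventions} Throughout, $V$ is of CFT type, has
central charge $c$, and is strongly generated by a finite set $\G$ of
homogeneous vectors of positive weight. We write
$Y(v,x)=\sum v_nx^{-n-1}$. A {\it module} is a finitely generated
grading-restricted generalized $V$-module, and intertwining operators may be
logarithmic. The space $C_1(W)$ is spanned by the $v_{-1}w$ with $v$ of
positive weight, and $C_2(W)$ by the $v_{-2}w$. We put $q_z=e^{2\pi iz}$,
$\log q_z=2\pi iz$ and $q=q_\tau$. The letter $C$ denotes constants which may
change from line to line. We use the operator $\U(x)=x^{L(0)}\U(1)$ of
\cite[Section 1]{H3}. It does not raise weights, and it satisfies
$\U(1)\omega=(2\pi i)^2(\omega-\frac{c}{24}\mathbf{1})$ and
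\begin{equation}\label{conj}
\U(1)\Y(w,x)\U(1)^{-1}=\Y(\U(e^{2\pi ix})w,e^{2\pi ix}-1).
\end{equation}

\section{Norms on modules}

The weights of a module $M$ lie in finitely many cosets of $\Z$. The
{\it level} $|u|$ of a homogeneous vector $u$ is its weight minus the lowest
weight in the same coset. This gives $M=\coprod_{n\ge0}M_n$, and $L(0)=n+D$
on $M_n$, where $D$ is a module endomorphism. For homogeneous $v\in V$ put
$v(m)=v_{m+|v|-1}$. This operator lowers the level by $m$.

For an intertwining operator $\Y$ of type $\binom{\tilde M}{W\,M}$, put
$I(w)=\Y(w,1)$ with $\log1=0$, and let $I(w)(p)$ be its component lowering
the level by $p$. For homogeneous $a\in V$ and $k\ge1$, the Jacobi identity
gives
\begin{align}
[a(m),I(w)(p)]&=\sum_{r\ge0}\binom{m+|a|-1}{r}I(a_rw)(m+p),\label{comm}\\
I(a_{-k}w)(p)&=\sum_{m<0}\beta_k(m)\,a(m)I(w)(p-m)
+\sum_{m\ge0}\beta_k(m)\,I(w)(p-m)a(m)\notag\\
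&\qquad+\sum_{r\ge0}\lambda_r I(a_rw)(p).\label{normal}
\end{align}
Here $\beta_k(m)=\binom{-m-|a|}{k-1}$, and the constants $\lambda_r$ depend
only on $|a|$ and $k$. To obtain (\ref{normal}), take the usual normally
ordered product and move the finitely many modes with $-|a|<m<0$ to the left
by (\ref{comm}). These formulas apply in particular to $W=V$, with
$I(v)(p)=v(p)$.

Fix $n_0$ such that $E=M_{\le n_0}$ generates $M$, and fix a homogeneous
basis of $E$.

\begin{lemma}\label{span}
The vectors $a^1(-n_1)\cdots a^k(-n_k)e$ with $a^i\in\G$, $n_i\ge1$ and
$e\in E$ span $M$, and $\dim M_n\le Ce^{C\sqrt n}$.
\end{lemma}
\pf
Give a product of modes of elements of $\G$ the degree equal to the sum of
their weights. Such products applied to $E$ span $M$. By (\ref{comm}) and
strong generation, the commutator of modes of $a,a'\in\G$ acts on any vector
as a finite sum of products of degree less than $|a|+|a'|$. By induction on
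the degree, we may therefore put the modes in any fixed order. Place the
$a(m)$ with $m\ge0$ on the right, where they preserve $E$. The remaining
ordered products are counted by colored partitions.
\epfv

Let $\mathcal{C}$ be a finite, possibly empty, set of homogeneous vectors
$g\in V$ of positive weight such that $a_0g\in C_2(V)$ for all $a\in V$. We
treat $\G$ and $\mathcal{C}$ as disjoint sets of labels. Fix
$\eta\in(0,1/4)$, let $N$ be a large integer, and put $R=N^{1+\eta}$.

A {\it word} is an expression $x^1(-n_1)\cdots x^k(-n_k)e$ of level at most
$N$, with $x^i\in\G\cup\mathcal{C}$, $n_i\ge1$ and $e$ in the basis of $E$.
Its {\it cost} is the product of the costs of its letters. A letter $a(-n)$
with $a\in\G$, and a letter $g(-n)$ with $g\in\mathcal{C}$ applied to a word
of level $\ell$, have the respective costs
$$\frac{R^{|a|}}{n},\qquad N^{-1/4}R^{|g|}\exp(\ell N^{-3/2}).$$
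All costs are at least $1$. For $u\in M_{\le N}$, let $\|u\|=\|u\|_N$ be the
infimum of $\sum|\lambda_j|\cost(u_j)$ over all expressions
$u=\sum\lambda_ju_j$ in words $u_j$. There are finitely many words and they
span $M_{\le N}$, so this is a norm. It is additive over the levels.

From now on, terms of level greater than $N$ are omitted from all sums of
norms. The definition gives
\begin{equation}\label{create}
\|a(-n)u\|\le\frac{R^{|a|}}{n}\|u\|,\quad
\|g(-n)u\|\le3N^{-1/4}R^{|g|}\|u\|,\quad \|Du\|\le C\|u\|.
\end{equation}
A word has at most $N$ letters, so also $\|u\|_{N+b}\le C\|u\|_N$ for fixed
$b$. We write $A\lesssim B$ if $A\le(\log N)^CB$. Here $C$ may depend on the
modules and on finitely many fixed vectors, but not on $N$, on mode indices,
on levels or on $u$. Consider the statement
$$(\mathrm{H}_\ell)\qquad\sum_{m\ge0}\|a(m)u\|\le R^{|a|}\|u\|
\quad\mbox{for all }a\in\G,\ u\in M_{\le\ell}.$$

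\begin{lemma}\label{composite}
Assume $(\mathrm{H}_\ell)$. For fixed homogeneous $v\in V$ and all
$u\in M_{\le\ell}$,
\begin{align}
\sum_p\|v(p)u\|&\lesssim R^{|v|}\|u\|,\label{e1}\\
\|v(-s)u\|&\lesssim s^{-1}R^{|v|}\|u\|\qquad(s\ge1),\label{e2}\\
\sum_{|p|\le T}\|v(p)u\|&\lesssim TR^{|v|-1}\|u\|\qquad
(T\ge1,\ v\in C_2(V)).\label{e3}
\end{align}
\end{lemma}
\pf
We prove the first two estimates by induction on $|v|$, the case of
$\mathbf{1}$ being clear. Let $v=a_{-k}b$ with $a\in\G$, and apply
(\ref{normal}). Its last sum involves vectors of smaller weight. In the
other two sums $|m|\le N$, so $|\beta_k(m)|\lesssim R^{k-1}$. For $m<0$ use
(\ref{create}) and $\sum_{n\le N}1/n\lesssim1$. For $m\ge0$ use
$(\mathrm{H}_\ell)$ and the fact that $a(m)u\in M_{\le\ell}$. This gives
(\ref{e1}).

For (\ref{e2}), the terms with $m\le-s/2$ gain a factor $2/s$ from
(\ref{create}), and are summed by (\ref{e1}) for $b$. In every other term the
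mode of $b$ has index at most $-s/2$, and (\ref{e2}) for $b$ applies.

The space $C_2(V)$ is spanned by the $a_{-k}b$ with $a\in\G$ and $k\ge2$.
Indeed, $C_2(V)$ is the first step of Li's decreasing filtration, which is
finite in each weight, and the associated graded algebra is commutative and
is generated by $V/C_2(V)$ as a differential algebra \cite{L2}. For such a
vector $v$ we have $|\beta_k(m)|\lesssim(1+|m|)R^{k-2}$, and the last sum in
(\ref{normal}) is covered by (\ref{e1}). For $m<0$, the factor $1+|m|$ is
cancelled by (\ref{create}). For $m>2T$, it is cancelled by (\ref{e2}) for
$b$, since $m-p\ge m/2$. In these two ranges the sum over $m$ is
$\lesssim R^{|v|-1}\|u\|$ for each $p$. For $0\le m\le2T$, bound $1+m$ by
$3T$ and sum over $m$ and $p$ by $(\mathrm{H}_\ell)$ and (\ref{e1}).
\epfv

\begin{thm}\label{modes}
For all large $N$, $(\mathrm{H}_N)$ holds. Hence (\ref{e1})--(\ref{e3}) hold
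for all $u\in M_{\le N}$.
\end{thm}
\pf
We use induction on $\ell$. It suffices to bound $\sum_m\|a(m)u\|$ by
$R^{|a|}\cost(u)$ for a word $u=x^1(-n_1)\cdots x^k(-n_k)e$ of level $\ell$.
Let $u_i$ be the word to the right of the $i$th letter, and let $j_i$ be the
number of letters from $\mathcal{C}$ to its left. Commute $a(m)$ through $u$.
The term containing $a(m)e$ contributes at most $C\cost(u)$. In the term
containing the commutator with the $i$th letter, the letters to the left act
at levels lower by $m$ than they do in $u$. Therefore
\begin{equation}\label{unroll}
\frac{\sum_{m\ge0}\|a(m)u\|}{\cost(u)}\le C+\sum_{i=1}^k\sum_{m=0}^N
e^{-mj_iN^{-3/2}}\,
\frac{\|[a(m),x^i(-n_i)]u_i\|}{\cost(x^i(-n_i)u_i)}.
\end{equation}
Since $|u_i|<\ell$, Lemma \ref{composite} applies to $u_i$. As
$|a_rx|=|a|+|x|-r-1$, formulas (\ref{comm}) and (\ref{e1}) give
\begin{equation}\label{crude-comm}
\sum_{m=0}^N\|[a(m),x^i(-n_i)]u_i\|\lesssim R^{|a|+|x^i|-1}\cost(u_i).
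\end{equation}
So a letter from $\G$ contributes $\lesssim R^{|a|}n_i/R$ to (\ref{unroll}),
and all these letters together contribute $\lesssim R^{|a|}N^{-\eta}$.

Now let $x^i=g\in\mathcal{C}$. Put $T_i=\min\{N,N^{3/2}(\log N)^2/j_i\}$, with
$T_i=N$ if $j_i=0$. For $T_i<m\le N$ the exponential in (\ref{unroll}) is
less than $1/R$, and we use (\ref{crude-comm}). For $m\le T_i$ we use
(\ref{comm}). The term $r=0$ is bounded by (\ref{e3}), since
$a_0g\in C_2(V)$. For $r\ge1$ the binomial coefficient is
$\lesssim T_iR^{r-1}$, and we use (\ref{e1}). The contribution of this letter
is thus
$$\lesssim\frac{(T_i+n_i)R^{|a|+|g|-2}}{N^{-1/4}R^{|g|}}.$$
The $j_i$ are distinct for distinct letters from $\mathcal{C}$, so
$\sum(T_i+n_i)\lesssim N^{3/2}$. These letters together contribute
$\lesssim R^{|a|}N^{-1/4}$.

The right-hand side of (\ref{unroll}) is therefore at most
$C+(\log N)^CN^{-\eta}R^{|a|}$, with $C$ independent of $\ell$. For large $N$
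this is at most $R^{|a|}$.
\epfv

\begin{rema}
{\rm If $V$ is unitary, the squared Hilbert norm of $v(m)$ on $V_n$ is the
spectral radius of $v(m)^*v(m)$, which (\ref{e1}) bounds polynomially in
$n+|m|$. So $V$ satisfies polynomial energy bounds in the sense of
\cite{CKLW}. A different sufficient condition is given in \cite{Int}.}
\end{rema}

\section{Tame modules and estimates for intertwining operators}

Put $R_W=W/C_2(W)$. Recall that $R_V$ is a graded Poisson algebra, with
product and bracket induced by $a_{-1}b$ and $a_0b$. The same modes make
$R_W$ a Poisson module, which is finitely generated when $W$ is
$C_1$-cofinite. The operator $L(-1)$ induces an $R_V$-linear endomorphism $t$
of $R_W$ of degree $1$, commuting with every $a_0$.

If $W$ is tame, we may take the homogeneous part of an integral equation for
$t$. We obtain $\nu\ge1$ and vectors $g^i\in V_i$, central in $R_V$, such
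that
\begin{equation}\label{tame}
L(-1)^\nu w+\sum_{i=1}^{\nu}g^i_{-1}L(-1)^{\nu-i}w\in C_2(W)\qquad(w\in W).
\end{equation}

\begin{prop}\label{examples}
A $C_1$-cofinite module $W$ is tame in each of the following cases:
\begin{enumerate}
\item $W=V$, or $W$ is $C_2$-cofinite.
\item The bracket of $R_V$ is zero. This includes the Heisenberg, Virasoro
and principal $\mathcal{W}$-algebras.
\item $W$ is a quotient of a $C_1$-cofinite module $W^0$ with $R_{W^0}$ free
over $R_V$.
\item $V$ is a quotient of the universal affine algebra of a simple Lie
algebra at a noncritical level.
\item $V$ is quasi-lisse, that is, $\operatorname{Spec}R_V$ has finitely many
symplectic leaves.
\end{enumerate}
\end{prop}
\pf
In the first case $t$ is nilpotent, and in the second the Cayley--Hamilton
theorem applies. In the third, write $a_0=\{a,\cdot\}+\Gamma_a$ in a
homogeneous basis of $R_{W^0}$. The matrix $T$ of $t$ satisfies
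$\{a,T\}=[T,\Gamma_a]$, so its characteristic polynomial has central
coefficients. In the fourth, $W$ is a quotient of a module induced from a
finite-dimensional module of the current algebra. The third case applies to
it over the universal algebra, whose Poisson center maps to that of $R_V$.

In the last case let $B$ be the image of $R_V[t]$ in the endomorphisms of
$R_W$, and let $\mathfrak{p}$ be a minimal prime of $B$. It is graded, and it
is stable under the derivations $[a_0,\cdot]$, which kill $t$. The domain
$B/\mathfrak{p}$ is finite over a Poisson quotient $A$ of $R_V$, and
$\operatorname{Spec}A$ has a dense leaf. The minimal polynomial of $t$ over
the fraction field of $A$ has central, hence constant, coefficients. As $t$
has degree $1$, it lies in $\mathfrak{p}$. So $t$ is nilpotent.
\epfv

\begin{thm}\label{intertwiner}
Let $W$ be tame. Suppose that $\mathcal{C}$ contains the nonzero $g^i$ of
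(\ref{tame}) and that $\eta<1/(8\nu+4)$. Let $\Y$ be an intertwining operator
of type $\binom{\tilde M}{W\,M}$ and let $w\in W$. Then for all large $N$ and
all $u\in M_{\le N}$,
$$\sum_p\|I(w)(p)u\|\le\exp(N^{1-\eta/2})\|u\|.$$
\end{thm}
\pf
Choose $n_1$ with $W_n\subset C_1(W)$ for $n>n_1$, and a homogeneous basis
$\mathcal{B}$ of $W_{\le n_1}$. Let $b(\ell)$ be the least constant such that
$$\sum_p\|I(w)(p)u\|\le b(\ell)R^{|w|}\|u\|\qquad
(w\in\mathcal{B},\ u\in M_{\le\ell}).$$
A homogeneous vector of level greater than $n_1$ is a sum of vectors
$v_{-1}w'$. By (\ref{normal}), (\ref{e1}) and induction on $|w|$, the same
inequality therefore holds for each fixed homogeneous $w\in W$, with
$\lesssim$ in place of $\le$.

Let $u=x(-n)u'$ be a word of level $\ell$ and let $w\in\mathcal{B}$. In
$x(-n)I(w)(p)u'$ the letter $x(-n)$ may act at a different level, which
changes its cost by a factor at most $\exp(N^{-1/2})$. By (\ref{comm}),
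$$\sum_p\|[x(-n),I(w)(p)]u'\|\lesssim b(\ell-n)R^{|w|+|x|-1}\cost(u').$$
The ratio of $R^{|x|-1}$ to the cost of $x(-n)$ is at most $nN^{-3/4}$. So for
large $N$,
$$\sum_p\|I(w)(p)u\|\le(1+3nN^{-1/2})\,b(\ell-n)R^{|w|}\cost(u).$$
It remains to treat the words without letters. Let $I_s(w,e)$ be the
component of $I(w)e$ of level $s$, and put
$$\varphi(s)=\sum_{w,e}R^{-|w|}\|I_s(w,e)\|,\qquad
\psi(s)=\sum_{w,e}\|I_s(w,e)\|,$$
where $w$ runs over $\mathcal{B}$ and $e$ over the basis of $E$. By induction
on $\ell$ we have shown that
\begin{equation}\label{reduce}
b(N)\le\exp(3N^{1/2})\sum_{s\le N}\varphi(s).
\end{equation}

The $L(-1)$-derivative property gives $I(L(-1)w)=[L(0),I(w)]-I(L(0)w)$. Since
$D$ is bounded, it follows that for $w\in\mathcal{B}$ and fixed $j\ge1$,
\begin{equation}\label{deriv}
\|I_s(L(-1)^jw,e)-s^jI_s(w,e)\|\le
C(1+s)^{j-1}\min\{R^{|w|}\varphi(s),\psi(s)\}.
\end{equation}

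We first derive a crude bound. Expand $I_s(L(-1)w,e)$ by repeated use of
(\ref{normal}). The modes $v(m)$ with $m\ge0$ act on the fixed
finite-dimensional space $E$. So the terms containing no mode $v(m)$ with
$m<0$ have total norm at most $C\psi(s)$. The other terms have total norm at
most $R^C\max_{s'<s}\psi(s')$. By (\ref{deriv}) with $j=1$, we get
$\psi(s)\le R^C\max_{s'<s}\psi(s')$ for $s$ larger than a constant. For the
finitely many other $s$ we have $\psi(s)\le R^C$. Hence
\begin{equation}\label{crude}
\varphi(s)\le\psi(s)\le R^{C(s+1)}.
\end{equation}

Now put $\mu=N^{-\eta}$, $s_0=N^{1-\eta}$ and
$$\Phi=\sum_{s\le N}e^{-\mu s}\varphi(s),\qquad
\Phi(w)=\sum_e\sum_{s\le N}e^{-\mu s}\|I_s(w,e)\|.$$
As above, $\Phi(w)\lesssim R^{|w|}\Phi$ for fixed homogeneous $w$. For
$w\in C_2(W)$ we have the better bound
\begin{equation}\label{c2gain}
\Phi(w)\lesssim\mu^{-1}R^{|w|-1}\Phi.
\end{equation}
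Indeed, apply (\ref{normal}) to $w=v_{-2}w'$. By (\ref{e2}),
$\beta_2(-n)v(-n)$ has norm $\lesssim R^{|v|}$, and
$\sum_{n\ge1}e^{-\mu n}\le\mu^{-1}$. The other terms involve vectors of level
less than $|w|$.

Apply $I_s(\cdot,e)$ to (\ref{tame}) with $w\in\mathcal{B}$ and $s\ge s_0$.
Expand each $g^i_{-1}$ by (\ref{normal}), and use (\ref{create}) for the modes
$g^i(-n)$. With (\ref{deriv}) this gives
\begin{align*}
s^\nu\|I_s(w,e)\|\lesssim{}&\ s^{\nu-1}R^{|w|}\varphi(s)
+\|I_s(w^\sharp,e)\|\\
&+N^{-1/4}R^{|w|}\sum_{i=1}^\nu R^is^{\nu-i}\sum_{n=1}^s\varphi(s-n).
\end{align*}
Here $w^\sharp$ is a fixed vector, the sum of an element of $C_2(W)$ of level
$|w|+\nu$ and of vectors of smaller level. Divide by $s^\nu R^{|w|}$, multiply
by $e^{-\mu s}$ and sum. By (\ref{c2gain}),
$$\sum_{s_0\le s\le N}e^{-\mu s}\varphi(s)\lesssim
\left(\frac1{s_0}+\frac{R^{-1}+N^{-1/4}}{\mu}
\Big(\frac R{s_0}\Big)^{\nu}\right)\Phi
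\lesssim N^{(2\nu+1)\eta-1/4}\,\Phi.$$
The exponent is negative, so the left-hand side is at most $\Phi/2$ for large
$N$. Thus $\Phi\le2\sum_{s<s_0}\varphi(s)$, and (\ref{crude}) gives
$$\sum_{s\le N}\varphi(s)\le e^{\mu N}\Phi\le\exp(CN^{1-\eta}\log N).$$
Together with (\ref{reduce}), this proves the theorem.
\epfv

\section{Convergence and genus-one correlation functions}

Let $\Y_i$ be intertwining operators of types
$\binom{\tilde W_{i-1}}{W_i\,\tilde W_i}$ for $i=1,\dots,n$. Put
\begin{equation}\label{product}
G(\mathbf{w};z)=\Y_1(\U(q_{z_1})w_1,q_{z_1})\cdots
\Y_n(\U(q_{z_n})w_n,q_{z_n}).
\end{equation}
When $\tilde W_0=\tilde W_n$, put
\begin{align}
F(\mathbf{w};z;\tau)&=\tr_{\tilde W_n}G(\mathbf{w};z)q^{L(0)-c/24}\notag\\
&=q^{-c/24}\tr_{\tilde W_n}I_1(\U(1)w_1)q_{t_1}^{L(0)}\cdots
I_n(\U(1)w_n)q_{t_n}^{L(0)},\label{trace}
\end{align}
where $t_i=z_{i+1}-z_i$ for $i<n$ and $t_n=\tau+z_1-z_n$. This is a multiple
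series, indexed by the levels $N_i$ in the modules $\tilde W_i$.

\begin{thm}\label{conv}
If $W_1,\dots,W_n$ are tame, the series (\ref{trace}) converges absolutely
and locally uniformly in the region $\im t_1,\dots,\im t_n>0$. On bounded
subsets of this region, the sum of the absolute values of its terms is at
most $\exp(Cd^{-C})$, where $d=\min_i\im t_i$.
\end{thm}
\pf
Choose one $\mathcal{C}$ and one $\eta$ for which Theorem \ref{intertwiner}
applies to all the $W_i$. For a given term, use the norms $\|\cdot\|_N$,
where $N$ is the maximum of the $N_i$ and a large constant. On level $N_i$,
the norm of $q_{t_i}^{L(0)}$ is at most $\exp(C|t_i|-2\pi N_i\im t_i)$. The
trace of an operator is at most its norm times the dimension. By Lemma
\ref{span} and Theorem \ref{intertwiner}, the term is at most
$C\exp(CN^{1-\eta/2}-2\pi d\sum_iN_i)$ on a bounded set. Summing over the
$N_i$ gives the result.
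\epfv

For analytic extension we need the following genus-zero properties of the
products (\ref{product}) with insertions in $W_1,\dots,W_n$, taken in any
order. The intertwining operators in them do not depend on the vectors.
\begin{enumerate}
\item[(G1)] The matrix coefficients of $G$ converge for
$\im z_1<\cdots<\im z_n$ and extend to multivalued analytic functions on the
region $z_i-z_j\notin\Z$ ($i\ne j$). For any other ordering of the $\im z_i$,
each branch is a product (\ref{product}) with its factors in that order.
\item[(G2)] When the $z_i-z_n$ ($i<n$) are small and have strictly decreasing
moduli, each branch is an iterate
$\Y(\U(q_{z_n})\mathcal{X}(\mathbf{w};z),q_{z_n})$. Here $\Y$ has type
$\binom{\tilde W_0}{W\,\tilde W_n}$ for some module $W$, and
$$\mathcal{X}(\mathbf{w};z)=\mathcal{X}_1(w_1,z_1-z_n)\cdots
\mathcal{X}_{n-1}(w_{n-1},z_{n-1}-z_n)w_n\in\overline{W}$$
is a product of intertwining operators. If all $z_i-z_n$ are multiplied by
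$s$, the homogeneous components of $\mathcal{X}$ give the expansion at $s=0$.
Conversely, every such iterate is a branch of a product (\ref{product}).
\end{enumerate}
These properties hold when $V$ is rational and its irreducible modules are
$C_1$-cofinite and have real weights. This is the genus-zero theory of
\cite{H1} and \cite{H2}, combined with (\ref{conj}) as in
\cite[Proposition 1.4]{H3}. When all $W_i=V$, they hold for any $V$, with
$W=V$ and $\mathcal{X}_i=Y$, by the duality of vertex operators.

The next lemma is a simple case of Levinson's theorem; the proof is the one
used for the inequality of Hardy--Littlewood and Fefferman--Stein \cite{FS}.

\begin{lemma}\label{walls}
Let $\mathcal{H}$ be a finite union of real hyperplanes. The holomorphic
functions $f$ on a ball which satisfy
$\log|f|\le A\operatorname{dist}(\cdot,\mathcal{H})^{-A}$, for a fixed $A>1$,
are locally uniformly bounded.
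\end{lemma}
\pf
The function $h=\log^+|f|$ is subharmonic. For $0<p<1/A$, the integral of
$h^p$ is bounded independently of $f$. Take a smaller closed ball, rescale it
to the unit ball of $\mathbb{R}^k$, and let $x_0$ maximize
$(1-|x|)^{k/p}h(x)$. On the ball of radius $r=(1-|x_0|)/2$ about $x_0$ we have
$h\le2^{k/p}h(x_0)$. The mean value inequality gives
$h(x_0)\le Ch(x_0)^{1-p}r^{-k}\int h^p$. Hence
$h(0)^p\le(2r)^kh(x_0)^p\le C\int h^p$.
\epfv

\begin{thm}\label{extension}
Suppose that the $W_i$ are tame and that (G1) holds. Then $F$ extends to a
multivalued analytic function on
$$X_n=\{(z,\tau)\mid\im\tau>0,\ z_i-z_j\notin\Z+\Z\tau\mbox{ for }i\ne j\}.$$
On the region of Theorem \ref{conv}, every branch is again a trace
(\ref{trace}). Let $F_N$ be the contribution to $F$ of level $N$ of
$\tilde W_n$. Then every branch of $\sum_NF_N$ converges locally uniformly on
the subset $\Omega\subset X_n$ where $|\im(z_i-z_j)|<\im\tau$ for all $i,j$.
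\end{thm}
\pf
By (G1), the $F_N$ are multivalued analytic functions on $\Omega$. Choose a
branch on a small ball in $\Omega$. The hyperplanes $\im z_i=\im z_j$ cut the
ball into finitely many pieces. On each piece $\sum_NF_N$ is a trace
(\ref{trace}) with permuted factors. By Theorem \ref{conv} and Lemma
\ref{walls}, its partial sums are locally uniformly bounded on the ball. By
Vitali's theorem they converge there.

Consider a point of $X_n$ at which the $\im z_i$ are distinct modulo
$\im\tau$. A {\it trace germ} at this point is obtained by translating the
$z_i$ by multiples of $\tau$ to a point of $\Omega$, ordering them by
imaginary part, and forming a trace (\ref{trace}). By absolute convergence,
the second line of (\ref{trace}) is invariant under cyclic permutations. So
the notion of a trace germ does not depend on the translations chosen.

Every point of $X_n$ is the center of a ball which one fixed choice of
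translations maps into $\Omega$. By the first paragraph, a trace germ at a
point of this ball extends to the whole ball, and gives trace germs off the
hyperplanes. Hence $F$ can be continued along every path, with the stated
property.
\epfv

We call these extensions {\it genus-one correlation functions}. Regarded as
multilinear maps from $W_1\times\cdots\times W_n$ to functions on the
universal cover of $X_n$, they form a vector space
$\mathcal{F}(W_1,\dots,W_n)$. By Theorem \ref{extension} it is stable under
deck transformations.

\section{Tempered one-point blocks}

For a Laurent series $f(x)$, put $v[f]=2\pi i\res_xf(x)Y(v,x)$. Let
$$\zeta=e^{2\pi ix},\qquad\xi=\zeta-1,\qquad
\hat\omega=(2\pi i)^{-2}\omega,\qquad\theta=\frac1{2\pi i}\frac{d}{d\tau}.$$
With $\wp_1$ the Weierstrass zeta function and $G_2$ the Eisenstein series of
weight $2$, put
\begin{equation}\label{P}
P(x;\tau)=\frac{\wp_1(x;\tau)-G_2(\tau)x}{2\pi i}
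=\frac\zeta\xi-\frac12-\sum_{n\ge1}\frac{q^n(\zeta^n-\zeta^{-n})}{1-q^n}.
\end{equation}
A {\it block} on a module $W$ is a linear map $w\mapsto S(w;\tau)$ from $W$
to holomorphic functions on the upper half plane such that
\begin{equation}\label{block}
S(v[f]w;\tau)=0,\qquad\theta S(w;\tau)=S(\hat\omega[P(\cdot;\tau)]w;\tau).
\end{equation}
The first identity is required for all $v\in V$ and all elliptic functions
$f$ with poles only on $\Z+\Z\tau$, including constants.

For an intertwining operator $\Y$ of type $\binom{M}{W\,M}$, put
$$F_\Y(w;\tau)=\tr_MI(\U(1)w)q^{L(0)-c/24}.$$
As a formal series, $F_\Y$ satisfies (\ref{block}). These are Zhu's
identities \cite{Z}, in the form given in \cite[Sections 2 and 3]{H3} and,
with logarithms, in \cite{F}. Their proofs use only the Jacobi identity and
the cyclicity of the trace. By Theorem \ref{conv}, $F_\Y$ is a block when $W$
is tame.

Give $W$ the norms of Section 1 with $\mathcal{C}$ empty, and put
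$H(\tau)=2+|\tau|+1/\im\tau$. We call a block $S$ {\it tempered} if there is
a constant $C$ such that
\begin{equation}\label{tempered}
|S(w;\tau)|\le N^{CN}\exp(H(\tau)^C)\,\|w\|_N
\end{equation}
for all large $N$, all $w\in W_{\le N}$ and all $\tau$. Let $\mathcal{T}(W)$
be the space of tempered blocks. For
$\sigma=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta
\end{smallmatrix}\right)\in SL(2,\Z)$, put $j=\gamma\tau+\delta$, choose a
branch of $\log j$, and define
$$(S|\sigma)(w;\tau)=S(j^{-L(0)}w;\sigma\tau).$$

\begin{prop}\label{invariant}
If $S\in\mathcal{T}(W)$, then $S|\sigma\in\mathcal{T}(W)$.
\end{prop}
\pf
The identities (\ref{block}) for $S|\sigma$ follow from
$$j^{-L(0)}v[f(x)]j^{L(0)}=j^{1-|v|}v[f(jx)],\qquad
P(x;\sigma\tau)=jP(jx;\tau)+\gamma jx$$
and $\hat\omega[x]=L(0)/2\pi i$. We have $H(\sigma\tau)\le H(\tau)^C$ and
$|\log j|\le C\log H(\tau)$. So the norm of $j^{-L(0)}$ on $W_{\le N}$ is at
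most $H(\tau)^{CN}\le N^{CN}e^{CH(\tau)}$.
\epfv

\begin{thm}\label{traces-tempered}
If $W$ is tame, then $F_\Y\in\mathcal{T}(W)$.
\end{thm}
\pf
Costs are at least $1$. So it suffices to bound $F_\Y(w;\tau)$ by
$n^{Cn}\exp(H(\tau)^C)$ for all words $w$ of level at most $n$, where
$n\ge2$. For $a\in\G$, formula (\ref{conj}) gives
$$\U(1)a_j\U(1)^{-1}=\sum_v\sum_{r\ge j}\lambda_{v,j,r}v_r.$$
Here $v$ runs over the homogeneous components of $\U(1)a$, and
$\lambda_{v,j,r}$ is the coefficient of $x^r$ in
$(2\pi i)^{-j-1}(\log(1+x))^j(1+x)^{|v|-1}$. By Cauchy's estimate,
$|\lambda_{v,j,r}|\le C^{1+|j|+|r|}$.

Thus $\U(1)w$ is a combination of vectors $v^1_{r_1}\cdots v^k_{r_k}e$, with
$k\le n$ and with the $v^i$ and $e$ in fixed finite sets. The negative $r_i$
have sum at least $-Cn$. A nonzero vector has nonnegative level, so
$\sum|r_i|\le Cn$. There are at most $C^n$ such vectors, and their
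coefficients are at most $C^n$.

We remove the modes one at a time by the Jacobi identity
$$I(v_rw')=\sum_{m\ge0}(-1)^m\binom rm
\big(v_{r-m}I(w')-(-1)^rI(w')v_m\big).$$
For components between levels at most $\ell$, the intermediate levels and the
relevant $m$ are at most $\ell+|r|+C$. Starting from level $s$, all levels
stay below $N=s+Cn$. By (\ref{e1}), each step multiplies the bound by at most
$N^{C(1+|r|)}$. Theorem \ref{intertwiner}, applied to the finitely many $e$,
shows that $I(\U(1)w)(0)$ has norm at most $N^{Cn}\exp(N^{1-\eta/2})$ on
$M_s$. Hence, with $y=\im\tau$,
$$|F_\Y(w;\tau)|\le n^{Cn}e^{C|\tau|}\sum_{s\ge0}(1+s)^{Cn}
\exp(Cs^{1-\eta/2}-2\pi ys).$$
Finally, $(1+s)^{Cn}e^{-\pi ys}\le(CnH)^{Cn}\le n^{Cn}e^{CH}$, and
$\sum_s\exp(Cs^{1-\eta/2}-\pi ys)\le\exp(H^C)$.
\epfv

\section{Zhu's algebra and the behavior at the cusp}

As in \cite[Section 6]{H3}, put $v\bullet w=v[\zeta/\xi]w$. Let $\tilde O(W)$
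be the span of the vectors $v[f]w$, where $f$ is a rational function of
$\zeta$ which has no pole other than $\zeta=1$ and vanishes at $0$ and
$\infty$. By (\ref{conj}), $\U(1)$ identifies $\tilde A(V)=V/\tilde O(V)$ with
Zhu's algebra \cite{Z}, and $\tilde A(W)=W/\tilde O(W)$ with the
Frenkel--Zhu bimodule \cite{FZ}. The right action of $v$ is $v[1/\xi]$, so the
two actions differ by $v[1]=2\pi iv_0$. The class of $\hat\omega$ is central,
and it acts on a lowest weight space of weight $h$ as $h-c/24$. Since
$(L(-1)a)[f]=-a[df/dx]$, the space $\tilde O(V)$ is spanned by the vectors
$a\circ b=a[\zeta/\xi^2]b$.

We need two identities, which underlie the construction of $\tilde A(V)$ in
\cite{H3}:
\begin{align}
(a\bullet b)\bullet w-a\bullet(b\bullet w)&=\sum_{k\ge0}
\big(a[\zeta\xi^{-k-2}]\,b[\zeta\xi^k]
+b[\zeta\xi^{-k-2}]\,a[\zeta\xi^k]\big)w,\label{assoc}\\
(a\circ b)\bullet w&=\sum_{k\ge0}(k+1)
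\big(a[\zeta\xi^{-k-2}]\,b[\zeta^2\xi^{k-1}]\notag\\
&\qquad\qquad\qquad-b[\zeta^2\xi^{-k-3}]\,a[\zeta\xi^k]\big)w.\label{ideal}
\end{align}
They follow from the Jacobi identity, on expanding the kernels
$\zeta_1\zeta_2/((\xi_1-\xi_2)\xi_2)$ and
$\zeta_1\zeta_2^2/((\xi_1-\xi_2)^2\xi_2)$ in powers of $\xi_2/\xi_1$ and of
$\xi_1/\xi_2$.

For the rest of this section assume that $\dim\tilde A(V)<\infty$. Let
$v^1=\mathbf{1},v^2,\dots,v^d$ represent a basis, and define a matrix $B$ by
$\hat\omega\bullet v^i\equiv\sum_jB_{ij}v^j$ modulo $\tilde O(V)$. For
$w=\sum w_n$ with $w_n\in W_n$, put $\|w\|'_N=\sum100^n\|w_n\|_N$. We call a
family of operators $K(\tau)$ on $W$ {\it admissible} if, for some $b$ and
$C$, it raises levels by at most $b$ and satisfies
$$\|K(\tau)w\|'_{N+b}\le N^C\|w\|'_N$$
for $\im\tau\ge1$, large $N$ and $w\in W_{\le N}$. Sums and products of
admissible families are admissible.

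\begin{lemma}\label{system}
There are admissible families $K_i(\tau)$ such that every block satisfies
$$\theta S(v^i\bullet w)=\sum_jB_{ij}S(v^j\bullet w)+qS(K_i(\tau)w)
\qquad(\im\tau\ge1).$$
\end{lemma}
\pf
Suppose that $f$ is holomorphic for $0<|x|\le1/10$, has order at least
$k\ge-1$ at $0$, and satisfies $|f|\le A$ on $|x|=1/10$. Its $j$th Laurent
coefficient is at most $10^jA$, and $v_j$ lowers the level by $j+1-|v|$. So
(\ref{e1}) gives
\begin{equation}\label{test}
\|v[f]w\|'_{N+|v|}\le N^CA\,10^{-k}\|w\|'_N,
\end{equation}
with $C$ independent of $f$ and $k$. Note that $|\xi|<1$ and $1/2<|\zeta|<2$
for $|x|\le1/10$.

Now let $f=\zeta^m\xi^{-l}$ with $m\in\{1,2\}$ and $l>m$, and put
$f^\tau(x)=\sum_{n\ne0}f(x+n\tau)$. Then $f+f^\tau$ is elliptic, so
\begin{equation}\label{periodize}
S(v[f]w)=-S(v[f^\tau]w).
\end{equation}
For $\im\tau\ge1$, the function $f^\tau$ is holomorphic on $|x|\le1/10$ and is
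bounded there by $C2^l|q|$.

Apply $S$ to (\ref{assoc}) or (\ref{ideal}), and use (\ref{periodize}) on the
left factor of each term. By (\ref{test}), the $k$th term becomes an operator
of norm at most $N^C(k+1)2^k10^{-k}|q|$. So in both cases the result has the
form $qS(K(\tau)w)$ with $K$ admissible. By (\ref{P}), (\ref{block}) and
(\ref{test}), $\theta S(w)-S(\hat\omega\bullet w)$ has the same form. Apply
this to $v^i\bullet w$. Then use (\ref{assoc}) to pass to
$(\hat\omega\bullet v^i)\bullet w$, and (\ref{ideal}) to pass to
$\sum_jB_{ij}v^j\bullet w$.
\epfv

\begin{prop}\label{leading}
Let $S\in\mathcal{T}(W)$ be nonzero. There are $\rho\in\mathbb{R}$,
$\varepsilon>0$ and functionals $s_{r,k}\in W^*$, not all zero, such that for
every $w\in W$, as $\tau=iy\to i\infty$,
\begin{equation}\label{asymp}
S(w;\tau)=\sum_{r,k}s_{r,k}(w)\,q^r(\log q)^k+O(e^{(\rho-\varepsilon)y}).
\end{equation}
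Here $r$ runs over the eigenvalues of $B$ with $-2\pi\re r=\rho$, and
$0\le k<d$. The $s_{r,k}$ vanish on $\tilde O(W)$ and on all $v_0w$, and, with
$s_{r,d}=0$,
\begin{equation}\label{jordan}
s_{r,k}(\hat\omega\bullet w-rw)=(k+1)s_{r,k+1}(w).
\end{equation}
Moreover, $S(w;\tau)=O(e^{C\im\tau})$ at the top of each vertical strip, with
$C$ independent of $w$.
\end{prop}
\pf
For $\phi\in W^*$, let $|\phi|_N$ be the norm of its restriction to
$(W_{\le N},\|\cdot\|'_N)$. Put $S_i(w)=S(v^i\bullet w)$, so that $S_1=S$. By
(\ref{tempered}) there is $C_1$ such that
$$|S_i|_N,\ |S\circ K_i(\tau)|_N\le N^{(C_1-1)N}\exp(H(\tau)^{C_1})$$
for $y=\im\tau\ge1$ and $N\ge N_0$. Let $\mathfrak{X}$ be the Banach space of
functionals with $\|\phi\|=\sup_{N\ge N_0}N^{-C_1N}|\phi|_N<\infty$, and give
$\mathfrak{X}^d$ the maximum norm. The function $\Sv=(S_1,\dots,S_d)$ is
locally bounded in $\mathfrak{X}^d$ and is holomorphic on each vector of $W$.
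Hence it is holomorphic. By admissibility there is $C_2$ with
$$N^{-C_1N}|S\circ K_i(\tau)|_N\le
\min\{N^{C_2}\|S\|,\ N^{-N}\exp(H(\tau)^{C_1})\}.$$
Put $\kappa=\pi/C_2$. Use the first bound for $N\le e^{\kappa y}$ and the
second for $N>e^{\kappa y}$. By Lemma \ref{system}, in each half strip
$|\re\tau|\le X$, $y\ge1$,
\begin{equation}\label{inequality}
\|\theta\Sv-B\Sv\|\le e^{-\pi y}\|\Sv\|+C_X\exp(-e^{\kappa y}).
\end{equation}
The number $\kappa$ does not depend on $X$. Gronwall's inequality, along the
imaginary axis and then horizontally, gives the last assertion of the
proposition. In particular,
$$\rho=\limsup_{y\to\infty}y^{-1}\log\|\Sv(iy)\|<\infty.$$

Suppose that $\rho=-\infty$. Gronwall's inequality, applied downward from
$y'>y$, gives
$$\|\Sv(iy)\|\le e^{C(y'-y)}\|\Sv(iy')\|
+C\int_y^{y'}e^{C(s-y)}\exp(-e^{\kappa s})\,ds.$$
Let $y'\to\infty$, and then move horizontally. We find that
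$f(\tau)=S(w;\tau)$ is $O(\exp(-\frac12e^{\kappa y}))$ in the half strip with
$X=\pi/\kappa$. For $\lambda>0$, the function
$f(\tau)\exp(\lambda e^{-i\kappa\tau/2})$ tends to $0$ at infinity in this
half strip, and its second factor has modulus $1$ on the vertical sides. By
the maximum principle,
$$|f(iy)|\le C\exp\big(\lambda(e^{\kappa/2}-e^{\kappa y/2})\big),$$
with $C$ independent of $\lambda$. Letting $\lambda\to\infty$ gives $f=0$.
This contradicts $S\ne0$, so $\rho$ is finite.

By (\ref{inequality}), $\theta\Sv-B\Sv=O(e^{(\rho-3)y})$ on the imaginary
axis. We solve by variation of constants. On the generalized eigenspaces of
$B$ with $-2\pi\re r>\rho-5/2$ we integrate from $\infty$, and on the others
from $1$. This gives
$$\Sv(iy)=q^B\Sv_0+O(e^{(\rho-2)y})$$
for a constant $\Sv_0\in\mathfrak{X}^d$. By the definition of $\rho$, the
largest growth rate among the nonzero terms
$\mathbf{s}_{r,k}q^r(\log q)^k$ of $q^B\Sv_0$ is exactly $\rho$. Let $s_{r,k}$
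be the first components of the terms of this rate. They satisfy
(\ref{asymp}). By uniqueness of such expansions, the $i$th component of
$\mathbf{s}_{r,k}$ is $s_{r,k}(v^i\bullet\cdot)$. So the $s_{r,k}$ are not all
zero.

The right-hand side of (\ref{periodize}) is a finite combination of values of
$S$ with coefficients $O(q)$. So the $s_{r,k}$ vanish on $\tilde O(W)$. They
vanish on the $v_0w$ by (\ref{block}). Finally, $\theta q^B=Bq^B$ gives
$(B-r)\mathbf{s}_{r,k}=(k+1)\mathbf{s}_{r,k+1}$, whose first component is
(\ref{jordan}).
\epfv

\begin{thm}\label{finite}
Suppose that $\dim\tilde A(V)<\infty$ and that $W$ is $C_1$-cofinite. Then
$\mathcal{T}(W)$ is finite-dimensional and modular invariant. Its elements are
finite sums of terms $\tau^kq^rf(w;q)$ with $f$ holomorphic in $|q|<1$. If $W$
is tame, $\mathcal{T}(W)$ contains all the traces $F_\Y$.
\end{thm}
\pf
The vector $v\bullet w$ equals $v_{-1}w$ plus vectors of lower level. So
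$\tilde A(W)$ is finitely generated over $\tilde A(V)$, and is
finite-dimensional. The number $\rho$ in (\ref{asymp}) is determined by $S$
and takes finitely many values. It defines a finite filtration of
$\mathcal{T}(W)$. The coefficients $s_{r,k}$ embed each quotient of this
filtration in a finite sum of copies of $\tilde A(W)^*$. Hence
$\dim\mathcal{T}(W)<\infty$.

Let $\tau\mapsto\tau+1$ act on a basis of $\mathcal{T}(W)$ by the matrix
$e^{2\pi iA}$. After multiplication by $q^{-A}$, this basis is periodic and
has at most exponential growth in a vertical strip. So it is meromorphic at
$q=0$, with pole order bounded independently of $w$. The other assertions are
Proposition \ref{invariant} and Theorem \ref{traces-tempered}.
\epfv

\section{Modular invariance}

In this section $V$ is rational. Then $V$ has finitely many irreducible
modules $M$, every module is a finite direct sum of these, and $\tilde A(V)$
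is the direct sum of the algebras $\operatorname{End}M_0$ (\cite{Z},
\cite{DLM1}). We also use the theorem of Frenkel--Zhu and Li (\cite{FZ},
\cite{L1}; see also \cite[Section 6]{H3}). It states that, for irreducible
$M$, the map $\Y\mapsto I(\U(1)\,\cdot\,)(0)|_{M_0}$ is an isomorphism from
the intertwining operators of type $\binom{M}{W\,M}$ to the bimodule maps
$\tilde A(W)\to\operatorname{End}M_0$. None of these results assumes
$C_2$-cofiniteness.

\begin{thm}\label{one-point}
Let $V$ be rational and let $W$ be a tame module, for example $W=V$. Then
$\mathcal{T}(W)$ is spanned by the traces $F_\Y$ over irreducible modules. In
particular, these traces span a finite-dimensional modular invariant space.
\end{thm}
\pf
Let $S\in\mathcal{T}(W)$ be nonzero, with expansion (\ref{asymp}). The central
element $\hat\omega$ acts semisimply on $\tilde A(W)$. By (\ref{jordan}),
$s_{r,0}$ is killed by a power of $\hat\omega-r$, and hence by $\hat\omega-r$
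itself. So $s_{r,k}=0$ for $k\ge1$.

The functional $s_{r,0}$ on $\tilde A(W)$ takes the same values on left and
right products, since it vanishes on the $v_0w$. The bimodule $\tilde A(W)$ is
a direct sum of spaces of linear maps between lowest weight spaces. Therefore
$$s_{r,0}(w)=\sum_M\tr_{M_0}\phi_M(w)$$
for bimodule maps $\phi_M:\tilde A(W)\to\operatorname{End}M_0$, where $M$ runs
over the irreducible modules of lowest weight $r+c/24$. Let $\Y_M$ correspond
to $\phi_M$. Then $\sum_MF_{\Y_M}$ is tempered by Theorem
\ref{traces-tempered}, and it equals $s_{r,0}q^r+O(|q^{r+1}|)$.

Subtract these traces from $S$, for each $r$ in (\ref{asymp}). The result is
zero or is a tempered block with smaller $\rho$. Since $\rho$ takes finitely
many values, we reach zero after finitely many steps.
\epfv

The proof of the next result adapts an argument of Anderson and Moore
\cite{AM}; see also \cite{DLM2}.

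\begin{cor}\label{weights}
If $V$ is rational, then $c$ and the weights of all irreducible modules are
rational numbers.
\end{cor}
\pf
Let $\chi=q^a\sum_na_nq^n$ be the character of an irreducible module, where
$a=h-c/24$. Let $\phi$ be a field automorphism of $\C$. The conjugate of $V$
by $\phi$ satisfies our hypotheses, and it has a character
$\chi^\phi=q^b\chi$ with $b=\phi(a)-a$. By Theorem \ref{one-point}, both
$\chi(-1/\tau)$ and $\chi^\phi(-1/\tau)$ are finite combinations of
characters. At $\tau=iy$ their ratio is $e^{-2\pi b/y}$, which tends to $1$.
So for a common $\rho$ they have the forms
$e^{\rho y}(Q_j(y)+O(e^{-\varepsilon y}))$, $j=1,2$, where $Q_1$ and $Q_2$ are
nonzero trigonometric polynomials with real frequencies.

A nonzero such polynomial does not tend to $0$. Since $Q_2-Q_1\to0$, we get
$Q_1=Q_2$. Then $bQ_1(y)=O(1/y)$, so $b=0$. Thus $a$ is fixed by every $\phi$,
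and is rational. The module $V$ is irreducible with $h=0$, so $c$ is rational
too.
\epfv

\begin{thm}\label{main}
Let $V$ be a rational, strongly finitely generated vertex operator algebra of
CFT type, and let $W_1,\dots,W_n$ be modules. Assume either that every
irreducible module is tame or that all $W_i=V$. Then the traces
(\ref{trace}) converge and extend analytically to $X_n$, and the space
$\mathcal{F}(W_1,\dots,W_n)$ is finite-dimensional. For every $F$ in this
space and every
$\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)
\in SL(2,\Z)$, each branch of
$$F\left((\gamma\tau+\delta)^{-L(0)}w_1,\dots,(\gamma\tau+\delta)^{-L(0)}w_n;
\frac{z_1}{\gamma\tau+\delta},\dots,\frac{z_n}{\gamma\tau+\delta};
\frac{\alpha\tau+\beta}{\gamma\tau+\delta}\right)$$
is again in $\mathcal{F}(W_1,\dots,W_n)$.
\end{thm}
\pf
By Corollary \ref{weights}, properties (G1) and (G2) hold. So Theorems
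\ref{conv} and \ref{extension} apply. There are finitely many irreducible
modules, and the fusion rules involved are finite because the $\tilde A(W_i)$
are finite-dimensional \cite{L1}. Hence $\mathcal{F}(W_1,\dots,W_n)$ is
finite-dimensional.

Let the $z_i-z_n$ be as in (G2), with $|z_i-z_n|<\frac14\min\{1,\im\tau\}$.
Consider a branch of a genus-one correlation function given by an iterate as
in (G2), with $W$ irreducible. Every branch is a finite sum of these. Let
$\pi_r$ be the projection onto $W_r$. We claim that this branch equals
\begin{equation}\label{cluster}
\sum_{r\ge0}F_\Y(\pi_r\mathcal{X}(\mathbf{w};z);\tau).
\end{equation}

Take the $w_i$ homogeneous, and let $h$ be the lowest weight of $W$ minus the
sum of their weights. Multiply all $z_i-z_n$ by $s$. For $0<|s|<2$ the
resulting points lie in $\Omega$. By (G1) and (G2), each $s^{-h}F_N$ is
holomorphic in $|s|<2$. Its coefficient of $s^r$ is the contribution of level
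$N$ to the $r$th term of (\ref{cluster}). By Theorem \ref{extension},
$\sum_Ns^{-h}F_N$ converges uniformly on $|s|=3/2$, hence on the enclosed
disc. Weierstrass's theorem identifies the Taylor coefficients of the sum, and
setting $s=1$ proves the claim.

Let $\sigma$ be the given matrix and put $j=\gamma\tau+\delta$. Choose the
$z_i-z_n$ so small that the claim applies both at $(z,\tau)$ and at
$(z/j,\sigma\tau)$. For suitable branches, the $L(0)$-conjugation formula
gives
$$\mathcal{X}(j^{-L(0)}\mathbf{w};z/j)=j^{-L(0)}\mathcal{X}(\mathbf{w};z).$$
So the transform of (\ref{cluster}) is
$\sum_r(F_\Y|\sigma)(\pi_r\mathcal{X}(\mathbf{w};z);\tau)$.

Under either hypothesis $W$ is tame. By Theorem \ref{one-point},
$F_\Y|\sigma$ is a finite sum $\sum_kF_{\Y^k}$. This is an identity of maps on
all of $W$, so the $\Y^k$ do not depend on $r$ or on the vectors. The
transform is therefore
$$\sum_k\sum_{r\ge0}F_{\Y^k}(\pi_r\mathcal{X}(\mathbf{w};z);\tau).$$
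By the converse in (G2) and the claim, each inner sum is a branch of a
genus-one correlation function. So one branch of the transform lies in
$\mathcal{F}(W_1,\dots,W_n)$. Since this space is stable under deck
transformations, all branches do.
\epfv

\begin{rema}
{\rm The description of the branches in Theorem \ref{extension} and the
expansion (\ref{cluster}) are the genus-one commutativity and associativity of
\cite[Section 4]{H3} in the present setting.}
\end{rema}

\begin{rema}
{\rm Beyond $C_1$-cofiniteness, tameness is used only through (\ref{tame}), to
improve the bound (\ref{crude}) in the proof of Theorem \ref{intertwiner}. We
know no $C_1$-cofinite module which is not tame. When $\tilde A(V)$ is
finite-dimensional but $V$ is not rational, it is natural to expect that
$\mathcal{T}(W)$ is spanned by pseudo-traces, as in \cite{M2} and \cite{H4}.
We have not proved this.}
\end{rema}

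\end{document}
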